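\documentclass{amsart}
\usepackage{times,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{otherth}{Theorem}
\renewcommand{\theotherth}{\Alph{otherth}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Bn}{\mathbb{B}_n}
\newcommand{\Sn}{\mathbb{S}_n}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Weak factorization with an optimal number of terms]
{Weak factorization with an optimal number of terms for Hardy and Bergman spaces on the unit ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32A35, 32A36, 47B35}
\keywords{Weak factorization, Hardy spaces, Bergman spaces, sums of squares}

\begin{abstract}
We prove that every function in a Hardy or weighted Bergman space $A^q_\beta$, $0<q<\infty$, on the unit ball of $\C^2$ is a sum of two products of functions in $A^{2q}_\beta$, with control of the norms. This number is optimal. On the ball of $\C^n$, $\lceil n/2\rceil+1$ products suffice for large $q$, and this is optimal when $n$ is even and $\beta>n-1$. For Bergman spaces, two products suffice in every dimension if one of the two factor exponents is large.
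\end{abstract}

\maketitle

\section{Introduction}

On the unit disk, every function in the Hardy space $H^q$ is a product of two functions in $H^{2q}$. This goes back to F. Riesz, and Horowitz \cite{ho} proved the same for weighted Bergman spaces. Neither theorem survives on the unit ball $\Bn$ of $\C^n$ with $n\ge2$, where Gowda \cite{Gow} showed that the products form a set of the first category.

The usual substitute is a weak factorization $f=\sum_k g_kh_k$ with $\sum_k\|g_k\|\,\|h_k\|\le C\|f\|$. Coifman, Rochberg and Weiss \cite{crw} found one for $H^1(\Bn)$. Pau and Zhao \cite{pz} found one for the weighted Bergman spaces with exponent $q>1$, and Chen and Liu \cite{cl} extended it to holomorphic tent spaces. The corresponding question for $H^q(\Bn)$, $q>1$, is raised in \cite{ab}. These theorems allow infinitely many products, whereas Gowda's theorem only rules out a single one. In this paper we ask how many products are really needed.

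For $0<p<\infty$ and $\beta>-1$, let $A^p_\beta$ be the space of holomorphic functions on $\Bn$ with
$$
\|f\|_{p,\beta}^p=\int_{\Bn}|f(z)|^p(1-|z|^2)^\beta\,dv(z)<\infty,
$$
where $dv$ is normalized volume. We put $A^p_{-1}=H^p$. Our main result answers the question in dimension two.

\begin{thm}\label{two}
Let $0<q<\infty$ and $\beta\ge-1$. Every $f\in A^q_\beta(\mathbb{B}_2)$ can be written as
$$
f=g_1h_1+g_2h_2,\qquad \|g_i\|_{2q,\beta},\ \|h_i\|_{2q,\beta}\le C\|f\|_{q,\beta}^{1/2},
$$
where $g_i,h_i\in A^{2q}_\beta(\mathbb{B}_2)$ and $C$ depends only on $q$ and $\beta$.
\end{thm}

By Gowda's theorem the number two cannot be lowered. In higher dimensions we obtain the following.

\begin{thm}\label{half}
Let $n\ge2$ and $\beta\ge-1$.
\begin{itemize}
\item[(i)] There is $q_0=q_0(n,\beta)$ such that, for $q_0\le q<\infty$, every $f\in A^q_\beta(\Bn)$ is a sum of $\lceil n/2\rceil+1$ products of functions whose $A^{2q}_\beta$ norms are at most $C\|f\|_{q,\beta}^{1/2}$.
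\item[(ii)] If $2k\le n$ and $4k<n+1+\beta$, then for each $0<q<\infty$ some $f\in A^q_\beta(\Bn)$ is not a sum of $k$ products of functions in $A^{2q}_\beta$.
\end{itemize}
In particular, if $n$ is even, $\beta>n-1$ and $q\ge q_0$, then the least number of products is exactly $n/2+1$.
\end{thm}

The growth with the dimension disappears when the exponents of the factors are far apart. By \cite{Gow}, the number two is again optimal in the next result.

\begin{thm}\label{unequal}
Let $n\ge2$, $0<q<\infty$ and $\beta>-1$. If $p_1<\infty$ is large enough and $1/p_1+1/p_2=1/q$, then every $f\in A^q_\beta(\Bn)$ can be written as $f=g_1h_1+g_2h_2$, with $g_i\in A^{p_1}_\beta$, $h_i\in A^{p_2}_\beta$ and $\|g_i\|_{p_1,\beta}\|h_i\|_{p_2,\beta}\le C\|f\|_{q,\beta}$.
\end{thm}

In \cite{pz} the factorization comes from estimates for Hankel forms, by duality, and duality does not count terms. We solve a quadratic equation instead. Since $a^2+b^2=(a+ib)(a-ib)$, both Theorem \ref{two} and Theorem \ref{half}(i) follow from the next statement.

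\begin{thm}\label{squares}
Let $\beta\ge-1$ and $0<q<\infty$. Suppose that $n=2$, or that $q\ge q_0(n,\beta)$. Then every $f\in A^q_\beta(\Bn)$ has the form
$$
f=g_1^2+\dots+g_{n+2}^2,\qquad \|g_i\|_{2q,\beta}^2\le C\|f\|_{q,\beta}.
$$
\end{thm}

\textit{Remarks.} We build $G=(g_1,\dots,g_{n+2})$ one frequency scale at a time. Each increment is almost orthogonal to the current value of $G$, so the squares of the lengths add. Of the $n+1$ orthogonal directions, one is spent on the equation. The other $n$ are just enough to make $|G|$ grow at every point of the sphere. In general the increments have to be small, which is why $q$ has to be large. A sum of four squares, however, admits linear families of similitudes, and for $n=2$ these allow increments of any polynomial size.

The use of orthogonal increments of rapidly growing frequency is borrowed from Nash \cite{na} and from the construction of proper holomorphic maps \cite{low,dor}. Lacunary series of Ryll--Wojtaszczyk polynomials \cite{rw} are a standard way to prescribe the growth of a holomorphic map; see \cite{ad}. What we add is a way to do this while preserving a nonlinear equation. Theorem \ref{squares} also answers the question in \cite{ab} for equal exponents, in the stated range. In terms of Hankel forms this reads as follows.

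\begin{cor}
Let $2<p<\infty$, with $n=2$ or $p\ge 2q_0(n,-1)$, and let $b\in H^2(\Bn)$. The form $\ip{gh}{b}_{H^2}$, defined on polynomials, is bounded on $H^p\times H^p$ if and only if $b\in H^{p/(p-2)}$.
\end{cor}

Indeed, if the form is bounded, we factor a polynomial $f$ and dilate the factors to get $|\ip fb_{H^2}|\le C\|f\|_{H^{p/2}}$. The converse is H\"older's inequality.

Section \ref{pre} collects the tools. Section \ref{maj} constructs a regular majorant of $f$ and shows how to correct small errors in the equation. Theorem \ref{squares} is proved in Section \ref{main}, and Theorems \ref{half}(ii) and \ref{unequal} in Section \ref{further}. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for a two-sided estimate.

\section{Preliminaries}\label{pre}

For $w,w'\in\C^m$ put $w\cdot w'=\sum w_iw_i'$, $Q(w)=w\cdot w$ and $\ip w{w'}=w\cdot\overline{w'}$. On $\Bn$ put
$$
\delta(z)=1-|z|^2,\qquad \Lambda(z,w)=\frac{|1-\ip zw|^2}{\delta(z)\delta(w)}.
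$$
Thus $\Lambda$ is the squared hyperbolic cosine of the Bergman distance. We denote the radial derivative by $Rf$, and normalized measure on the unit sphere $\Sn$ by $\sigma$. The operator
$$
P_tF(z)=c_t\int_{\Bn}\frac{F(a)\,\delta(a)^t}{(1-\ip za)^{n+1+t}}\,dv(a),\qquad t>-1,
$$
reproduces $A^1_t$, and for $s>0$
\begin{equation}\label{FR}
\int_{\Bn}\frac{\delta(a)^t\,dv(a)}{|1-\ip za|^{n+1+t+s}}\lesssim\delta(z)^{-s};
\end{equation}
see \cite{zhu}. We need a special case of Skoda's division theorem \cite{sk}, as well as the maximal and area theorems \cite{ru,ahb}.

\begin{otherth}\label{skoda}
Let $m>n$, let $G:\Bn\to\C^m$ be holomorphic and let $\varphi$ be plurisubharmonic. If $I=\int|G|^{-4n-2}e^{-\varphi}dv$ is finite, then there is a holomorphic $Y$ with $G\cdot Y=1$ and $\int|Y|^2|G|^{-4n}e^{-\varphi}dv\le2I$.
\end{otherth}

\begin{otherth}\label{area}
Let $0<q<\infty$, and let $\Gamma(\zeta)$ be Kor\'anyi regions of any fixed aperture. The functions $\sup_{\Gamma(\zeta)}|f|$ and $(\int_{\Gamma(\zeta)}|Rf|^2\delta^{1-n}dv)^{1/2}$ have $L^q(\sigma)$ norm at most $C\|f\|_{H^q}$.
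\end{otherth}

The formula $d(\zeta,\xi)=|1-\ip\zeta\xi|^{1/2}$ defines a metric on $\Sn$, whose balls of radius $t\le1$ have measure $\asymp t^{2n}$. For $z=r\xi\in\C^n$ and $\la\ge1$ we write
$$
\rho(z,\zeta)=d(\xi,\zeta)+|1-r|^{1/2},\qquad \Theta_\la(z)=1+\la|1-r|.
$$
A positive function $h$ on $\Sn$ is \emph{$N$-moderate at scale $y$} if
$$
h(\xi)\le(1+d(\zeta,\xi)/y)^Nh(\zeta)\qquad(\zeta,\xi\in\Sn).
$$
Sums, products and real powers of moderate functions are moderate.

\begin{lemma}\label{cauchy}
Let $\zeta\in\Sn$.
\begin{itemize}
\item[(i)] If $F$ is holomorphic and $|F|\le1$ on $\{\rho(z,\zeta)<y\}$, where $y\le1$, then $|F(z)-F(\zeta)|\lesssim\rho(z,\zeta)/y$ on that set.
\item[(ii)] Let $F$ be holomorphic for $|z|<1+1/\la$, with $|F(r\xi)|\le h(\xi)$ and $h$ $N$-moderate at scale $\la^{-1/2}$. Then $|F(z)-F(\zeta)|\le C_Nh(\zeta)\,t(1+t)^N$, where $t=\la^{1/2}\rho(z,\zeta)$.
\end{itemize}
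\end{lemma}

\begin{proof}
Take $\zeta=(1,0,\dots,0)$. The set in (i) contains $\{|1-z_1|<cy^2,\ |z'|<cy\}$, and on it $|1-z_1|\le\rho^2$ and $|z'|\le3\rho$. Now use the Schwarz lemma. Part (ii) follows from (i) if $t<1$, and is trivial otherwise.
\end{proof}

For $\chi\in C_c^\infty(0,\infty)$, and $F$ on $\Sn$ with scalar, vector or matrix values, define the polynomial
$$
T_{\chi,\la}F(z)=\int_{\Sn}\sum_k\chi(k/\la)\binom{n-1+k}{k}\ip z\xi^kF(\xi)\,d\sigma(\xi).
$$
This operator multiplies homogeneous holomorphic polynomials of degree $k$ by $\chi(k/\la)$.

\begin{lemma}\label{kernel}
Fix $\zeta$ and suppose that $|F(\xi)|\le(1+\la^{1/2}d(\xi,\zeta))^N$ on $\Sn$. Then, for every $s$,
$$
|T_{\chi,\la}F(r\xi)|\le C_{\chi,N,s}\,\Theta_\la^{-s}\qquad\text{if } d(\xi,\zeta)\le\la^{-1/2},\quad 0\le r\le1+2/\la.
$$
\end{lemma}

\begin{proof}
Repeated summation by parts bounds the kernel by $C_s\la^n(1+\la|1-\ip z\xi|)^{-s}$ for $|z|\le1+2/\la$ and every $s$. Since $1+\la|1-\ip z\xi|\asymp(1+\la^{1/2}\rho(z,\xi))^2$, it only remains to integrate.
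\end{proof}

The next lemma is a form of the quantitative transversality of Donaldson \cite{do} and Auroux \cite{au}. For completeness we give a short proof along their lines. Here $\nabla_TP(z)$ is the restriction of $dP(z)$ to $z^\perp$.

\begin{lemma}\label{poly}
There is $C=C(n)$ such that, for every integer $\la\ge2$, there are homogeneous polynomials $\Phi_1,\dots,\Phi_n,P$ of degree $\la$ satisfying, on $\Sn$,
$$
1\le\max_i|\Phi_i|\le C,\qquad 1\le|P|+\la^{-1/2}|\nabla_TP|\le C.
$$
\end{lemma}

\begin{proof}
We use the metric $\dist(\zeta,a)=\la^{1/2}(1-|\ip\zeta a|^2)^{1/2}$ on $\mathbb P^{n-1}$. Let $a\in\Sn$ and $c\in\C^n$. For the first assertion put $JF=F$ and $F_{a,c}=c\ip za^\la$. For the second put $JF=(F,\la^{-1/2}\nabla_TF)$ and
$$
F_{a,c}=\ip za^{\la-1}\Big(c_1\ip za+\la^{1/2}\sum_{i\ge2}c_i\ip z{a_i}\Big),
$$
where $a,a_2,\dots,a_n$ is an orthonormal basis. In both cases $JF(\zeta)$ lies in a space of dimension $n$. Moreover $|JF_{a,c}(a)|=|c|$ and $|JF_{a,c}(\zeta)|\lesssim|c|e^{-\dist(\zeta,a)}$. By Cauchy's estimates, $|JF|$ has Lipschitz constant $\lesssim\sup_{\Sn}|F|$. Hence $|JF_{a,c}(\zeta)|\ge|c|/2$ when $\dist(\zeta,a)\le c_0$, for some $c_0\le1$.

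Let $a$ run over a maximal $c_0$-separated set. For every sum $F=\sum F_{a,c_a}$ with $|c_a|\le1$, the supremum and the Lipschitz constant of $|JF|$ are at most some $C_1\ge1$. Given a large $K$, cover $\mathbb P^{n-1}$ by balls of radius $K$. This can be done with $k=k(n)$ families of balls, the centers in each family being $5K$-separated.

We start from $F=0$ and treat the families in turn. For a ball $D$ of the $i$th family, perturb the coefficients $c_a$, $a\in2D$, by independent vectors uniformly distributed in the ball of radius $\e_i$. At a given point of $D$, the probability that $|JF|\le t$ is at most $(2t/\e_i)^{2n}$. On the other hand, $D$ has a $t/(2C_1)$-net with $O((K/t)^{2n-2})$ points. So for $t_i=c\,\e_i^nK^{1-n}$, with $c$ small, some perturbation gives $|JF|\ge t_i/2$ on $D$.

Perform these perturbations for all the balls of the family at once. The other balls change $JF$ on $D$ by $O(e^{-K})$. If we take $\e_1=1/2$ and $\e_{i+1}=t_i/(16C_1)$, the later families change it by at most $t_i/8$. Since $t_k\gtrsim K^{-C}$, a large $K=K(n)$ gives $|JF|\ge t_k/4$ everywhere. Finally, multiply $F$ by a constant.
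\end{proof}

\section{Majorants and small corrections}\label{maj}

For a function of $y>0$, a dot denotes the derivative $-y\,\partial_y$.

\begin{lemma}\label{majorant}
Let $0\ne f\in A^q_\beta$. There is a positive function $\Omega(y,\zeta)$ on $(0,\infty)\times\Sn$, smooth and convex in $y$, with the following properties.
\begin{itemize}
\item[(i)] $0<\dot\Omega\le\gamma\Omega$, and $\Omega(y,\cdot)$ and $\dot\Omega(y,\cdot)$ are $N$-moderate at scale $y$.
\item[(ii)] At $z=e^{-y^2}\zeta$, $y\le1$, we have $|f|\lesssim\Omega$ and $y^4|Rf|^2\lesssim\Omega\dot\Omega$.
\item[(iii)] If $\beta>-1$, then $\int_0^1\!\int\Omega^qy^{2\beta+1}d\sigma\,dy\lesssim\|f\|_{q,\beta}^q$ and $\dot\Omega\ge\frac{1+\beta}q\,\Omega$. If $\beta=-1$, then $\sup_y\int\Omega^qd\sigma\lesssim\|f\|^q_{H^q}$.
\end{itemize}
All constants depend only on $n,q,\beta$. For large $q$, the number $N$ is independent of $q$, and $\gamma=O(1/q)$.
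\end{lemma}

\begin{proof}
Take a system of dyadic cubes $I$ in $(\Sn,d)$, as in \cite{hk}. Generation $k\ge0$ is a partition of $\Sn$ into sets of size $\ell_I=\varrho^k$, where $0<\varrho<1$ is fixed, and the partitions are nested. Each $I$ lies between two balls with center $\zeta_I$ and radii $\asymp\ell_I$. Let $u_I$ and $v_I$ be the suprema of $|f|+y^2|Rf|$ and of $y^2|Rf|$ on the box
$$
T_I=\{e^{-y^2}\zeta:\ \zeta\in I,\ \varrho\ell_I<y\le\ell_I\}.
$$
These boxes have bounded Bergman diameter, and their unit neighborhoods have bounded overlap. Put
$$
\psi_I(y,\zeta)=\Big(\frac{\ell_I}{\ell_I+y+d(\zeta,\zeta_I)}\Big)^\nu,\qquad \nu=2n\max(1,2/q)+\beta+3.
$$
A convergent nonzero sum $V=\sum c_I\psi_I$ with $c_I\ge0$ is log-convex in $y$ and satisfies $0<\dot V\le\nu V$. Both $V$ and $\dot V$ are $(\nu+1)$-moderate at scale $y$. This gives convexity and (i) for the functions defined below.

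Suppose first that $\beta>-1$, and let
$$
\Omega^q=y^{-1-\beta}\sum_Iu_I^q\,\ell_I^{1+\beta}\psi_I.
$$
Then $1+\beta\le q\dot\Omega/\Omega\le1+\beta+\nu$, and $\Omega\gtrsim u_I$ on $T_I$. This gives (ii). The integral in (iii) is $\lesssim\sum u_I^q\ell_I^{2n+2+2\beta}$, which is $\lesssim\|f\|^q_{q,\beta}$ by subharmonicity.

Now let $\beta=-1$. Put $m_I=\max_{J\supset I}u_J^q$ and $c_I=m_I-m_{I'}$, where $I'$ is the parent of $I$ (and $m_{I'}=0$ in generation zero). Define
$$
V_1=\sum c_I\psi_I,\qquad V_2=\sum v_I^2\psi_I,\qquad \Omega^2=V_1^{2/q}+\e V_2,
$$
with a constant $0<\e\le1$. On $T_I$ we have $V_1\gtrsim m_I$ and $\dot V_2\gtrsim v_I^2$, so (ii) holds. By Theorem \ref{area} and Cauchy's estimates,
$$
\int V_1(0,\cdot)\,d\sigma\lesssim\sum c_I\sigma(I)=\int\sup_{I\ni\zeta}u_I^q\,d\sigma(\zeta)\lesssim\|f\|_{H^q}^q.
$$
Also $\psi_I(0,\cdot)\lesssim(\mathcal M1_I)^{\nu/2n}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Since $\mathcal M$ is bounded on $L^p(\ell^r)$ for $1<p,r<\infty$ (the Fefferman--Stein inequality), Theorem \ref{area} gives
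$$
\|V_2(0,\cdot)\|_{L^{q/2}}\lesssim\Big\|\sum v_I^21_I\Big\|_{L^{q/2}}\lesssim\|f\|_{H^q}^2.
$$
This proves (iii).

It remains to make $\gamma$ small when $q\ge2\nu$. The triangle inequality gives $v_I^q\lesssim V_1(\ell_I,\zeta_I)\le V_1(y,\zeta)/\psi_I(y,\zeta)$. Since $\nu(1-2/q)\ge2n+1$, it follows that
$$
\dot V_2\lesssim V_1^{2/q}\sum_I\psi_I^{1-2/q}\frac y{\ell_I+y}\lesssim V_1^{2/q}\sum_{k\ge0}\frac{\varrho^ky}{(\varrho^k+y)^2}\lesssim V_1^{2/q}.
$$
So we may take $\gamma=2\nu/q$ if $\e$ is small enough.
\end{proof}

We now discretize. Let $M\ge4$ be an integer, and put $\la_j=M^{j+1}$, $y_j=\la_j^{-1/2}$ and $\Theta_j=\Theta_{\la_j}$ for $j\ge-1$. Define positive functions on $\Sn$ by
$$
W_j^2=\Omega(y_{j-1},\cdot)\quad(j\ge0),\qquad B_0=W_0,\qquad B_j^2=W_j^2-W_{j-1}^2\quad(j\ge1).
$$
Both $W_j$ and $B_j$ are $N$-moderate at scale $y_{j-1}$. By (i) and convexity, for $j\ge1$,
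\begin{equation}\label{B}
W_j\le M^\gamma W_{j-1},\qquad B_j\le M^{1/4}B_{j+1},\qquad \dot\Omega(y_{j-2},\cdot)\le2B_j^2.
\end{equation}
Fix $\chi_0\in C_c^\infty(-1,1)$ equal to $1$ near $0$. Let $f_j$ be obtained from $f$ by multiplying its homogeneous part of degree $k$ by $\chi_0(k/\la_{j-1})$. Then $f_0=f(0)$, and $f_j\to f$ in $\Bn$. We claim that, for every $s$,
\begin{align}
|(f_j-f_{j-1})(r\zeta)|&\le C_{M,s}B_j(\zeta)W_j(\zeta)\,\Theta_j^{-s},&& r\le1+2/\la_j,\label{df}\\
|f_j(r\zeta)|&\le C_MW_j(\zeta)^2\,\Theta_j^{N+1},&& r<1+1/\la_j.\label{fj}
\end{align}
Indeed, $f_j-f_{j-1}$ is the image of $\la_j^{-1}Rf(e^{-1/\la_{j-2}}\,\cdot)$ under $T_{\chi,\la_j}$, where $\chi(t)=(\chi_0(Mt)-\chi_0(M^2t))e^{M^2t}/t$. So \eqref{df} follows from (ii), \eqref{B} and Lemma \ref{kernel}. At $z_j=e^{-1/\la_{j-1}}\zeta$, property (ii) and the sum of \eqref{df} over the later indices give $|f_j(z_j)|\le C_MW_j^2$. Lemma \ref{cauchy}(ii), summed over the indices up to $j$, gives $|f_j(r\zeta)-f_j(\zeta)|\le C_MW_j^2\Theta_j^{N+1}$. Together these prove \eqref{fj}.

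A positive function $\omega$ on a ball $\{|z|<R\}$ is called \emph{$A$-tempered} if
$$
\omega(z)\le A\,\Lambda(z/R,w/R)^A\,\omega(w)
$$
for all $z,w$. By the Schwarz lemma, it is then $A$-tempered on all smaller balls.

\begin{lemma}\label{newton}
Given $m>n$ and $A,s\ge1$, there are $s',\e_0,C>0$ with the following property. Let $\la\ge1$, and let $G$ (with values in $\C^m$) and $E$ be holomorphic for $|z|<1+2/\la$, with $|G|$ $A$-tempered. Let $h$ be $A$-moderate at scale $\la^{-1/2}$, with $h\le A|G|$ on $\Sn$. If $\e\le\e_0$ and
$$
|E(r\zeta)|\le\e\,h(\zeta)|G(\zeta)|\,\Theta_\la^{-s'},
$$
then there is a map $p$, holomorphic for $|z|<1+1/\la$, such that
$$
Q(G+p)=Q(G)+E,\qquad|p(r\zeta)|\le C\e\,h(\zeta)\,\Theta_\la^{-s}.
$$
\end{lemma}

\begin{proof}
We may take $s$ large in terms of $A$. We first solve a linear problem on $\Bn$: \emph{if $|G|$ and $\omega$ are tempered and $|E|\le\omega|G|\delta^{-s}$, then $G\cdot Y=E$ has a holomorphic solution with $|Y|\lesssim\omega\delta^{-s}$.}

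For $a\in\Bn$, apply Theorem \ref{skoda} with $e^{-\varphi}=\Lambda(\cdot,a)^{-t}\delta^{-n-1}$. For large $t$ the function $\varphi$ is plurisubharmonic and $I\lesssim|G(a)|^{-4n-2}$. By the mean value inequality we get $Y_a$ with $G\cdot Y_a=1$ and $|Y_a(z)|\lesssim\Lambda(z,a)^{A'}/|G(a)|$, where $A'$ does not depend on $s$. We may choose $Y_a$ to be independent of $a$ on each set of a countable Borel partition of bounded Bergman diameter. Put
$$
Y(z)=c_t\int_{\Bn}Y_a(z)\frac{E(a)\,\delta(a)^t}{(1-\ip za)^{n+1+t}}\,dv(a).
$$
Then $G\cdot Y=P_tE=E$. The bound for $Y$ follows from \eqref{FR}, if we take first $s$ and then this new $t$ large enough.

Now let $R=1+2/\la$, $\Theta=\Theta_\la$ and
$$
\omega(z)=\sup_{\xi\in\Sn}h(\xi)\,(1+\la|1-\ip z\xi|)^{-A}.
$$
This function is tempered for $|z|<R$. Indeed, $1+\la|1-\ip z\xi|\asymp\la|R^2-\ip z\xi|$, and $|1-\ip za|\lesssim\Lambda(z,w)|1-\ip wa|$ on $\Bn$. Clearly $h(\zeta)\Theta^{-A}\le\omega(r\zeta)\lesssim h(\zeta)$. Put $R_i=1+(1+2^{-i})/\la$ for $i\ge1$. For $r<R_1$ we have $|G(\zeta)|\lesssim\Theta^A|G(r\zeta)|$. Hence, with $s'=s+2A$,
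$$
|E|\lesssim\e\,\omega|G|\Theta^{-s},\qquad\omega\Theta^{-s}\lesssim|G|\qquad(|z|<R_1).
$$

We run Newton's method from $G_1=G$ and $E_1=E$. Suppose that $|G_i-G|\le|G|/2$ and $|E_i|\le\e_i\omega|G|\Theta^{-s}$ for $|z|<R_i$. We have $\la\delta(z/R_i)\lesssim\Theta$ on this ball, and $\la\delta(z/R_i)\gtrsim2^{-i}\Theta$ for $|z|<R_{i+1}$. So the linear problem gives $p_i$ with
$$
2G_i\cdot p_i=E_i,\qquad |p_i|\lesssim2^{is}\e_i\,\omega\Theta^{-s}\quad(|z|<R_{i+1}).
$$
Put $G_{i+1}=G_i+p_i$ and $E_{i+1}=-Q(p_i)$. Then $Q(G_i)+E_i$ does not depend on $i$, and we may take $\e_{i+1}=C4^{is}\e_i^2$. If $\e_0$ is small, induction gives $\e_i\le4^{-s(i-1)}\e_1$, and the iteration continues indefinitely. The map $p=\sum p_i$ has the required properties.
\end{proof}

\section{Proof of Theorem \ref{squares}}\label{main}

Let $f\neq0$ and $m=n+2$, and keep the notation of Section \ref{maj}. We treat two cases together.
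\begin{itemize}
\item[(A)] $n=2$. We fix an integer $L\ge\max(1,100\gamma)$.
\item[(B)] $n$ is arbitrary and $q$ is large. We put $L=1$.
\end{itemize}
The integer $M$ will be large, depending only on $n,N,L$. In case (B) it is thus independent of $q$, and we choose $q_0$ so that $\gamma\le1/100$ and $M^{2\gamma}\le1+1/M$.

Constants $C$ and $O(\cdot)$ depend only on $n,N,L$, while constants $C_M$ may also depend on $M,q,\beta$. An estimate containing $\Theta^{-s}$ holds for every $s$, with a constant depending on $s$. We replace $f$ by $\kappa f$ without changing $\Omega$, where $\kappa>0$ is chosen last. So the right sides of \eqref{df} and \eqref{fj} gain a factor $\kappa$, and each quantity $C_M\kappa$ is as small as we wish.

\subsection{The induction}
We construct maps $G_j=\Delta_0+\dots+\Delta_j$ into $\C^m$, holomorphic for $|z|<1+1/\la_j$, with $Q(G_j)=f_j$. The first one is a constant vector with $Q(G_0)=f(0)$ and $|G_0|=\max W_0$. On $\Sn$ put
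$$
\Sigma_j=\sum_{l=1}^jM^{(l-j)/2}|\Delta_l|.
$$
For $j\ge1$ and $\zeta\in\Sn$ we require the following.
\begin{itemize}
\item[(a)] $|\Delta_j(\zeta)|\ge B_j(\zeta)$ and $|\Delta_j(r\zeta)|\le M^LB_j(\zeta)\,\Theta_j^{-4L}$.
\item[(b)] $|\Delta_j(z)-\Delta_j(\zeta)|\le M^{1/20}|\Delta_j(\zeta)|\,\rho(z,\zeta)/y_j$ if $\rho(z,\zeta)\le M^{-1/20}y_j$.
\item[(c)] $12\,|\ip{\Delta_j}{G_{j-1}}|\le|\Delta_j|\,(|\Delta_j|+\Sigma_{j-1})$ on $\Sn$.
\item[(d)] $\frac13|G_{j-1}(\zeta)|\le|G_j(r\zeta)|\le M^{L/2}|G_{j-1}(\zeta)|$ if $1-r\le M^{1/2}/\la_j$.
\item[(e)] There is a map $U_j:\Sn\to SO(m,\mathbb R)$, with Lipschitz constant at most $M^{1/20}/y_j$ for $d$, whose first two columns come from $\operatorname{Re}G_j,\operatorname{Im}G_j$ by the Gram--Schmidt process.
\end{itemize}
Property (e) also holds for $j=0$, with $U_0$ constant.

Assume these properties up to the index $j$. Since $\sum|\Delta_l|\Sigma_{l-1}\le2\sum|\Delta_l|^2$, property (c) places $|G_j|^2$ between $\frac12\sum_{l\le j}|\Delta_l|^2$ and $\frac32\sum_{l\le j}|\Delta_l|^2$ on $\Sn$. Hence, on $\Sn$,
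\begin{equation}\label{size}
\tfrac12W_j\le|G_j|\le2M^LW_j,\qquad\Sigma_j\le2|G_j|,\qquad|G_l|\le2|G_j|\quad(l\le j).
\end{equation}
Given $r$, let $l$ be the largest index in $[1,j]$ with $1-r\le M^{1/2}/\la_l$. If there is none, let $l=0$ and read $G_{-1}=G_0$, $W_{-1}=W_0$. For $l<i\le j$ we have $\Theta_i\ge M^{i-l-1/2}$. So $|\Delta_i(r\zeta)|\le M^{(l-i)/2}W_{l-1}(\zeta)$, by (a) and \eqref{B}. With (d) this gives
\begin{equation}\label{inside}
\tfrac14|G_{l-1}(\zeta)|\le|G_j(r\zeta)|\le2M^{L/2}|G_{l-1}(\zeta)|.
\end{equation}
Of the last increment $\Delta_j$, this estimate uses only (d) and the upper bound in (a).

Once the induction is complete, the theorem follows. By (a) and \eqref{B}, the maps $G_j$ converge locally uniformly in $\Bn$ to some $G_\infty$, and $Q(G_\infty)=f$. By \eqref{size} and \eqref{inside},
$$
|G_\infty(e^{-y^2}\zeta)|^2\le C_M\,\Omega(y,\zeta)\qquad(y\le1).
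$$
Lemma \ref{majorant}(iii) gives the norm estimate, and we divide $G_\infty$ by $\kappa^{1/2}$.

\subsection{The old data}
Suppose that the construction has been done up to the index $j-1$. Write $G,U,\Sigma$ for $G_{j-1},U_{j-1},\Sigma_{j-1}$, and $\la,y,\Theta$ for $\la_j,y_j,\Theta_j$. On $\Sn$ put
$$
x=G/|G|,\qquad b=4B_j/|G|.
$$
Then $b\le8M^{L/100}$, and $b\le8M^{-1/2}$ in case (B). Also $|Q(x)|\le C_M\kappa$ by \eqref{fj}.

Let $t=\rho(z,\zeta)/y$. Summing (b), we get
\begin{equation}\label{near}
|G(z)-G(\zeta)|\le M^{-9/20}\,t\,\Sigma(\zeta)\le M^{-1/5}\Sigma(\zeta)\qquad(t\le M^{1/4}).
\end{equation}
For $t>M^{1/4}$ we use (a) and Lemma \ref{cauchy}(ii), and bound the factor $M^L$ by $M^{-1/5}t^{4L+1}$. Thus, for all $z$ in the domain of $G$,
\begin{equation}\label{far}
|G(z)-G(\zeta)|\le CM^{-1/5}(1+t)^C\,\Sigma(\zeta).
\end{equation}
When $z=\xi\in\Sn$ we may exchange $\xi$ and $\zeta$. So the ratio $|G(\xi)|/|G(\zeta)|$ and its inverse both differ from $1$ by at most $CM^{-1/5}(1+t)^C$. Using also (e), and the moderateness of $B_j$ at scale $M^{1/2}y$, we obtain
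\begin{equation}\label{frozen}
\|U(\xi)-U(\zeta)\|+|b(\xi)/b(\zeta)-1|\le CM^{-1/5}(1+t)^C.
\end{equation}

\subsection{Some linear algebra}
Let $e_1,\dots,e_m$ be the standard basis, and let $e=(e_1+ie_2)/\sqrt2$. By (e), $U^{-1}x$ lies in the span of $e$ and $\bar e$, and $|x-Ue|\le C|Q(x)|\le1/M$. In case (B) let $v_i=e_{i+2}$ for $1\le i\le n$. In case (A) let $v_1=(e_3+ie_4)/\sqrt2$ and $v_2=\bar v_1$. Define skew-symmetric matrices by
$$
Z_i^0w=(w\cdot\bar e)\,v_i-(w\cdot v_i)\,\bar e,\qquad Z_i=UZ_i^0U^{-1}.
$$
Then
\begin{equation}\label{alg}
Z_i^0e=v_i,\qquad Z_i^0\bar e=0,\qquad Z_i^0Z_k^0e=-(v_i\cdot v_k)\,\bar e,\qquad\ip{Z_ix}x=0.
\end{equation}

In case (A) we use one more fact. The complex skew-symmetric $4\times4$ matrices split into the self-dual and the anti-self-dual ones. These two spaces are spanned by the left, and by the right, multiplications by imaginary quaternions. Each is invariant under conjugation by $SO(4)$, and each of its elements satisfies $X^2=\frac14(\tr X^2)I$. For such an $X$,
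\begin{equation}\label{quat}
Q((I+X)w)=(1-\tfrac14\tr X^2)\,Q(w).
\end{equation}
The matrices $Z_1^0$ and $Z_2^0$ correspond to the bivectors $(e_3\pm ie_4)\wedge(e_1-ie_2)$, so each lies in one of the two spaces.

\subsection{Enlarging $G$}
Let $\Phi_1,\dots,\Phi_n$ be the polynomials of degree $\la$ given by Lemma \ref{poly}. Let $T=T_{\chi,\la}$, for a fixed $\chi$ with $\chi(1)=1$. Define the skew-symmetric matrix polynomials
$$
X_i=\Phi_i^{L-1}\,T(bZ_i\Phi_i),
$$
and define $D$ by
$$
G+D=(I+X_1)(I+X_2)\,G\ \text{ in case (A)},\qquad G+D=e^{X_1+\dots+X_n}G\ \text{ in case (B)}.
$$
Fix $\zeta$. Below, the functions $b,x,U,Z_i,\Sigma,B_j,W_j$ are evaluated at $\zeta$ unless stated otherwise. By \eqref{frozen} and Lemma \ref{kernel},
\begin{equation}\label{Tb}
T(bZ_i\Phi_i)(z)=b\,\big(\Phi_i(z)Z_i+O(M^{-1/5}\Theta^{-s})\big)
\end{equation}
for $z=r\xi$ with $d(\xi,\zeta)\le y$ and $r\le1+2/\la$. In particular $\|X_i(r\zeta)\|\le Cb\,\Theta^{-s}$, since $|\Phi_i|\le Cr^\la$. By \eqref{size} and \eqref{inside},
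\begin{equation}\label{Dglobal}
|D(r\zeta)|\le C(b+b^2)\,\Theta^{-s}|G(r\zeta)|\le CM^{3L/4}B_j\,\Theta^{-s}.
\end{equation}
In case (B) we have $Q(G+D)=f_{j-1}$. In case (A) we apply \eqref{quat} to $X_1$ and $X_2$, and use \eqref{fj}. So in both cases
\begin{equation}\label{QD}
|Q(G+D)-f_{j-1}|(r\zeta)\le C_M\kappa B_j^2\,\Theta^{-s}.
\end{equation}

Next we describe $D$ near $\zeta$. Let $z$ be as in \eqref{Tb}, and assume also that $\rho(z,\zeta)\le M^{1/4}y$. Put
$$
\phi_i=b\,\Phi_i(z)^L,\qquad\mu_i=\min(1,b)+|\phi_i|.
$$
The purpose of the factor $\Phi_i^{L-1}$ is the inequality
$$
b\,|\Phi_i(z)|^{L-1}\le CM^{1/100}\mu_i.
$$
It is clear when $b\le1$, and when $b\geq1$ it holds because the left side equals $b^{1/L}|\phi_i|^{1-1/L}$. Hence the error in \eqref{Tb} is small relative to $\mu_i$, even if $b$ is a large power of $M$:
\begin{equation}\label{X}
X_i(z)=\phi_iZ_i+O(M^{-1/6}\mu_i).
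\end{equation}
Define
\begin{align*}
w&=\phi_1v_1+\phi_2v_2-\phi_1\phi_2\bar e,&\mu&=\mu_1+\mu_2+\mu_1\mu_2&&\text{in case (A)},\\
w&=\textstyle\sum\phi_iv_i,&\mu&=\textstyle\sum\mu_i&&\text{in case (B)}.
\end{align*}
By \eqref{near}, $G(z)=|G(\zeta)|(Ue+O(M^{-1/5}))$. So \eqref{alg} and \eqref{X} give
\begin{equation}\label{model}
D(z)=|G(\zeta)|\,\big(Uw+O(M^{-1/6}\mu)\big).
\end{equation}
In case (B), the higher terms of the exponential are $O(b^2)$ and are part of the error.

The vectors $e,\bar e,v_1,\dots,v_n$ are orthonormal. Therefore $1+\mu\le C|e+w|$, and for large $M$
\begin{equation}\label{Dd}
\tfrac12|G(\zeta)|\le|G(z)+D(z)|\le CM^{L/50}|G(\zeta)|.
\end{equation}
At $z=\zeta$ we have $\max|\phi_i|\ge b$, and so $\mu\le C|w|$. Thus
\begin{equation}\label{Da}
|D(\zeta)|\asymp\mu(\zeta)\,|G(\zeta)|,\qquad|D(\zeta)|\ge2B_j.
\end{equation}
If $\rho(z,\zeta)<M^{-1/40}y$, then $|\Phi_i(z)-\Phi_i(\zeta)|\le CM^{-1/40}$ by Lemma \ref{cauchy}. Since $bM^{-L/40}\le C\min(1,b)$, it follows that
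\begin{equation}\label{mu}
\mu_i(z)\le C\mu_i(\zeta).
\end{equation}
So $|D(z)|\le C|D(\zeta)|$ for these $z$, and Lemma \ref{cauchy}(i) yields
\begin{equation}\label{Db}
|D(z)-D(\zeta)|\le CM^{1/40}|D(\zeta)|\,\rho(z,\zeta)/y.
\end{equation}

We also need to know that $D$ is almost orthogonal to $G$. By \eqref{far} and the last identity of \eqref{alg} at $\xi$,
$$
|\ip{Z_i(\xi)x}x|\le CM^{-1/5}(1+d(\xi,\zeta)/y)^C\,\Sigma/|G(\zeta)|.
$$
Arguing as for \eqref{X}, we get $|\ip{X_i(\zeta)x}x|\le CM^{-1/6}\mu_i\Sigma/|G(\zeta)|$. Since $\bar e$ is orthogonal to $e$, \eqref{alg} and \eqref{X} also give $|\ip{X_iX_kx}x|\le CM^{-1/6}\mu^2$ at $\zeta$. The remaining terms in case (B) are $O(b^3)$. With \eqref{Da} we conclude that, on $\Sn$,
\begin{equation}\label{Dc}
|\ip DG|\le CM^{-1/6}|D|\,(|D|+\Sigma).
\end{equation}

\subsection{Restoring the equation}
On $\Sn$ define
$$
u=\frac{\bar x-\overline{Q(x)}\,x}{2|G|\,(1-|Q(x)|^2)},\qquad\text{so that}\qquad2G\cdot u=1,\quad\ip uG=0.
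$$
By (a) and \eqref{B} we have $\Sigma\le C_MB_j$. So \eqref{far} gives
$$
|u(\xi)-u(\zeta)|\le C_MB_jW_j^{-2}(1+d(\xi,\zeta)/y)^C.
$$
Let $F=f_j-f_{j-1}$. Choose a cutoff $\chi_1$, depending only on $M$, with $T_{\chi_1,\la}F=F$, and put $p=T_{\chi_1,\la}(uF)$. By \eqref{df} and Lemma \ref{kernel},
\begin{equation}\label{p}
|p(r\zeta)|\le C_M\kappa B_j\Theta^{-s},\qquad
|p(r\zeta)-u(\zeta)F(r\zeta)|\le C_M\kappa\frac{B_j^2}{W_j}\Theta^{-s}.
\end{equation}
Let $\widetilde G=G+D+p$ and $E=f_j-Q(\widetilde G)$. At the point $r\zeta$,
$$
E=\big[f_{j-1}-Q(G+D)\big]+\big[F-2G(\zeta)\cdot p\big]-2\big(G-G(\zeta)+D\big)\cdot p-Q(p).
$$
By \eqref{QD}, \eqref{p}, \eqref{far} and \eqref{Dglobal}, each of the four terms is at most $C_M\kappa B_j^2\Theta^{-s}$ in modulus.

By \eqref{Dglobal}, \eqref{Dd} and \eqref{p}, the increment $D+p$ satisfies (d) and the upper bound in (a) for $r<R=1+2/\la$. So \eqref{inside} holds for $\widetilde G$. Hence $|\widetilde G(r\zeta)|^2$ is comparable, with constants $C_M$, to $\Omega((\Theta/\la)^{1/2},\zeta)$. For $z=r\zeta$ and $z'=r'\xi$ in this ball, both $\Theta(z')/\Theta(z)$ and $\la\,d(\zeta,\xi)^2/\Theta(z)$ are $\lesssim\Lambda(z/R,z'/R)$. Thus Lemma \ref{majorant}(i) shows that $|\widetilde G|$ is $C_M$-tempered.

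We may now apply Lemma \ref{newton} with $h=B_j^2/W_j$. It gives $p'$ with
\begin{equation}\label{pp}
Q(\widetilde G+p')=f_j,\qquad|p'(r\zeta)|\le C_M\kappa\frac{B_j^2}{W_j}\Theta^{-4L}.
\end{equation}
Set $\Delta_j=D+p+p'$. Then $|p+p'|\le C_M\kappa B_j\Theta^{-4L}$. Moreover $|\ip{p+p'}G|\le C_M\kappa B_j^2$ on $\Sn$, by \eqref{p}, \eqref{pp} and $\ip uG=0$. Take $M$ large and then $\kappa$ small; neither choice depends on $j$ or $f$. Then (a) follows from \eqref{Dglobal} and \eqref{Da}. Property (b) follows from \eqref{Db} and from Lemma \ref{cauchy}(ii) applied to $p+p'$. Properties (c) and (d) follow from \eqref{Dc} and \eqref{Dd}.

\subsection{The new frame}
It remains to prove (e). Let $x_j=G_j/|G_j|$ on $\Sn$. By \eqref{size}, \eqref{near}, \eqref{Db} and the bound for $p+p'$, this map has Lipschitz constant at most $CM^{1/40}/y$. (For distances above $M^{-1/40}y$ there is nothing to prove.) By \eqref{model},
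$$
x_j=U\frac{e+w}{|e+w|}+O(M^{-1/6}).
$$
In case (B) let $\widetilde U=U$. In case (A) let $\widetilde U=UO_1O_2$, where
$$
O_i=\frac{I+\phi_iZ_i^0+\overline{\phi_iZ_i^0}}{(1+|\phi_i|^2)^{1/2}},\qquad\phi_i=b(\zeta)\Phi_i(\zeta)^L.
$$
The real skew-symmetric matrix $\phi_iZ_i^0+\overline{\phi_iZ_i^0}$ has scalar square and sends $e$ to $\phi_iv_i$. So its square is $-|\phi_i|^2I$, and $O_i\in SO(4,\mathbb R)$. From \eqref{alg} we find $O_1O_2e=(e+w)/|e+w|$. For $d(\xi,\zeta)<M^{-1/40}y$ we have $|b(\xi)/b(\zeta)-1|\le Cd(\xi,\zeta)/y$, by \eqref{near}. Together with \eqref{mu} and Lemma \ref{cauchy}(i), this shows that $\phi_i$ changes between $\zeta$ and $\xi$ by at most $CM^{1/40}(1+|\phi_i|)\,d(\xi,\zeta)/y$.

In both cases, therefore, $\widetilde U$ has Lipschitz constant at most $CM^{1/40}/y$, and $\widetilde U^{-1}x_j=e+O(M^{-1/6})$. For $v$ near $e$, let $S(v)\in SO(m,\mathbb R)$ be the result of the Gram--Schmidt process applied to $\operatorname{Re}v,\operatorname{Im}v,e_3,\dots,e_m$. It depends smoothly on $v$. So $U_j=\widetilde U\,S(\widetilde U^{-1}x_j)$ satisfies (e) when $M$ is large. This completes the induction and the proof. \qed

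\section{Further results}\label{further}

\subsection{The lower bound}

\begin{proof}[\textbf{Proof of Theorem \ref{half}(ii)}]
Let $m=2k$ and $\alpha=\beta+n-m$, so that $1+\alpha>m$. By Fubini's theorem and subharmonicity, restriction maps $A^p_\beta(\Bn)$ onto $A^p_\alpha(\mathbb B_m)$ for every $p$. So it is enough to find an example in $A^q_\alpha(\mathbb B_m)$. Choose $a$ with
$$
a_0:=\frac{m+1+\alpha}{2q}<a<\frac{1+\alpha}q.
$$
Let $P_j$ be the polynomial $P$ of Lemma \ref{poly}, in $m$ variables and of degree $\la_j=M^{j+1}$. Put
$$
f=c+\sum_{j\ge0}\la_j^aP_j.
$$
By Sard's theorem, we can choose the constant $c$ so that $f$ and $df$ have no common zero. Since $|f|\lesssim\delta^{-a}$, we have $f\in A^q_\alpha$. Consider $|f|+\la_j^{-1/2}|\nabla_Tf|$ on the sphere $|z|=r_j=e^{-1/\la_j}$. The $j$th term of the series contributes at least $e^{-1}\la_j^a$, and the $l$th at most $C\la_l^a(1+\la_l/\la_j)^{1/2}e^{-\la_l/\la_j}$. So, if $M$ is large, then for all large $j$
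$$
|f|+\la_j^{-1/2}|\nabla_Tf|\gtrsim\la_j^a\qquad(|z|=r_j).
$$

Suppose that $f=\sum_{i\le k}g_ih_i$ with factors in $A^{2q}_\alpha$, and let $G=(g_1,h_1,\dots,g_k,h_k)$. This map from $\mathbb B_m$ to $\C^m$ has no zero, since $f$ and $df$ would both vanish there. The pointwise estimate for Bergman functions and Cauchy's estimates give $|G|+\la_j^{-1/2}|\nabla_TG|\lesssim\la_j^{a_0}$ for $|z|=r_j$. By the product rule, $|G|\gtrsim\la_j^{a-a_0}$ on the whole of that sphere.

Thus $t=\min_{|z|=r_j}|G|>|G(0)|$ for some $j$. Then $G$ maps the component of $\{|z|<r_j,\ |G|<t\}$ containing $0$ properly to the ball of radius $t$ in $\C^m$. A proper holomorphic map between domains of equal dimension is onto \cite[Section 15.1]{ru}. So $G$ has a zero, which is a contradiction.
\end{proof}

\subsection{Factors with different exponents}
By the last argument, a zero-free map of the ball into $\C^2$ cannot tend to infinity at the boundary when $n\ge2$. It can, however, grow along most radii. This is enough when one factor has to grow only slowly.

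\begin{proof}[\textbf{Proof of Theorem \ref{unequal}}]
Keep the notation of Section \ref{maj}. Put
$$
\theta=q/p_1,\qquad w_j=W_j^{2\theta},\qquad\eta^2=16n\gamma\theta\log M.
$$
We take first $M$ large and then $\theta$ small, so that $\eta$ is small and $N\theta\le\eta$. By Lemma \ref{majorant},
\begin{equation}\label{w}
c\,\eta^2\le\log(w_j/w_{j-1})\le\eta^2/(16n).
\end{equation}
Choose $\Psi_j$ uniformly at random among the polynomials $\Phi_1,\dots,\Phi_n$ of degree $\la_j$ in Lemma \ref{poly}, independently for different $j$. For $v\in\C^2$ let $v^\perp=(-\bar v_2,\bar v_1)$. With $\chi(1)=1$, define $G_0=(\max w_0,0)$ and
$$
G_j=G_{j-1}+\Delta_j,\quad\Delta_j=T_{\chi,\la_j}(b_jG_{j-1}^\perp\Psi_j),\quad b_j=\eta\min\Big(1,\frac{w_{j-1}}{|G_{j-1}|}\Big).
$$
By induction,
\begin{equation}\label{slow}
\begin{split}
|\Delta_j(r\zeta)|&\le C_1\eta\,|G_{j-1}(\zeta)|\,\Theta_j^{-1},\\
|G_j(\xi)-G_j(\zeta)|&\le C_2\eta\,|G_j(\zeta)|\,d(\xi,\zeta)/y_j.
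\end{split}
\end{equation}
Indeed, if $C_2\eta\le1$, the second estimate at the index $j-1$ makes $|G_{j-1}|$ $1$-moderate at scale $y_j$. Lemma \ref{kernel} then gives the first estimate, with $C_1$ independent of $C_2$. Lemma \ref{cauchy} gives the second with the constant $\frac43(CC_1+C_2M^{-1/2})$, which is at most $C_2$ if $C_2=4CC_1$.

The component of $G_{j-1}^\perp(\xi)$ along $G_{j-1}(\zeta)$ has length at most $C_2\eta M^{-1/2}|G_{j-1}(\zeta)|\,d(\xi,\zeta)/y_j$. Hence Lemma \ref{kernel} gives, on $\Sn$,
$$
\log\frac{|G_j|}{|G_{j-1}|}=\frac12b_j^2|\Psi_j|^2+O\big((M^{-1/2}+\eta)\,\eta\,b_j\big).
$$
Let $Y_j=\log(|G_j|/w_j)$. Then $0\le Y_0\le C$ and $|Y_j-Y_{j-1}|\le1$. By \eqref{w}, the increment is negative when $Y_{j-1}$ exceeds a constant. So $Y_j\le C$ for all $j$. When $Y_{j-1}<0$, we have instead
$$
Y_j-Y_{j-1}\ge\eta^2H_j,\qquad H_j=\tfrac12\,1_{\{|\Psi_j|\ge1\}}-\tfrac1{8n}.
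$$
At a fixed $\zeta$ the variables $H_j$ are independent, and $|\Psi_j(\zeta)|\ge1$ with probability at least $1/n$. As $u=p_2\eta^2\le1$, we get $\mathbb E\,e^{-uH_j}\le e^{-u/(8n)}$. Looking at the last index with $Y_i\ge0$, we find
\begin{equation}\label{moment}
\mathbb E\,e^{-p_2Y_j(\zeta)}\lesssim\sum_{i=0}^j\mathbb E\prod_{l=i+1}^je^{-uH_l(\zeta)}\le C(p_1).
\end{equation}

Let $G=\lim G_j$, and write $\Omega(z)=\Omega(\sqrt{1-r},\zeta)$ for $z=r\zeta$. If $y_j<\sqrt{1-r}\le y_{j-1}$, then \eqref{slow} and Lemma \ref{cauchy} give $|G(z)-G_j(\zeta)|\le C\eta|G_j(\zeta)|$. Hence $|G|\lesssim\Omega^\theta$ and $(\Omega/|G|)^{p_2}\asymp\Omega^qe^{-p_2Y_j(\zeta)}$. By \eqref{moment} and Lemma \ref{majorant}(iii), we can fix the $\Psi_j$ so that
\begin{equation}\label{norms}
\int_{\Bn}\big(|G|^{p_1}+(\Omega/|G|)^{p_2}\big)\,\delta^\beta\,dv\lesssim\|f\|_{q,\beta}^q.
\end{equation}

It remains to divide $f$ by $G$. The preceding estimates show that $|G(z)-G(a)|\le C_M\eta|G(a)|$ for points at Bergman distance at most $1$. Let $\tau=(1+\beta)/(4q)$. For small $\eta$, a chain of such points gives
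$$
|G(z)-G(a)|\lesssim\eta\,\Lambda(z,a)^\tau|G(a)|\qquad(z,a\in\Bn),
$$
with a constant independent of $\eta$. Comparing both points at the height $y=|1-\ip za|^{1/2}$, we get from Lemma \ref{majorant} that
$$
\Omega(a)\lesssim\Omega(z)\Big(\frac{\delta(z)}{|1-\ip za|}\Big)^{2\tau}\Big(\frac{|1-\ip za|}{\delta(a)}\Big)^{\gamma/2}.
$$
So by \eqref{FR}, for a fixed large $t$,
$$
\int_{\Bn}\frac{\Lambda(z,a)^\tau\,\Omega(a)\,\delta(a)^t}{|1-\ip za|^{n+1+t}}\,dv(a)\lesssim\Omega(z).
$$
Let $\mathcal X$ be the Banach space of holomorphic functions with norm $\sup|F|/\Omega$, and put $SF=P_t(\overline GF/|G|^2)$. The last estimates give
$$
|SF|\lesssim\|F\|_{\mathcal X}\,\Omega/|G|,\qquad\|G\cdot SF-F\|_{\mathcal X}\lesssim\eta\,\|F\|_{\mathcal X}.
$$
For small $\eta$, the operator $F\mapsto G\cdot SF$ is therefore invertible on $\mathcal X$. Since $\|f\|_{\mathcal X}\lesssim1$, we obtain $f=G\cdot h$ with $|h|\lesssim\Omega/|G|$. The theorem now follows from \eqref{norms}.
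\end{proof}

\subsection{What remains open}
For $n\ge3$ and equal exponents, we have found the exact number of products only when $n$ is even, $\beta>n-1$ and $q$ is large. For odd $n$, and the same $\beta$ and $q$, our bounds differ by one. For Hardy spaces with large $q$ they are about $n/4$ and $n/2$. We do not know whether the restriction $q\ge q_0$ in Theorem \ref{half}(i) can be removed when $n\ge3$.

\end{document}
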